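\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Prim}{Prim}

\begin{document}
\title[Purely infinite algebras and twisted graphs]
{Purely infinite $C^*$-algebras via twisted topological graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
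\subjclass[2020]{Primary 46L05; Secondary 46L35, 19K35}
\keywords{$C^*$-algebras, topological graphs, $C^*$-diagonals,
universal coefficient theorem}

\begin{abstract}
We show that a stable, separable, nuclear, $\cO_\infty$-stable
$C^*$-algebra has a $C^*$-diagonal if and only if all of its ideals
satisfy the universal coefficient theorem, and that it is then the
$C^*$-algebra of a twisted topological graph. The primitive ideal
space is arbitrary. The proof includes an ideal-related form of a
theorem of Rosenberg and Schochet, in which continuous-trace algebras
take the place of commutative ones.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine which purely infinite
$C^*$-algebras, simple or not, can be built from topological graphs.
We consider the stable, separable, nuclear $C^*$-algebras $A$ with
$A\cong A\otimes\cO_\infty$. Our main result, Theorem~\ref{thm:main},
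says that three properties of such an algebra are equivalent: it is
the algebra of a twisted topological graph with only gauge-invariant
ideals; it has a $C^*$-diagonal; each of its ideals satisfies the
universal coefficient theorem (UCT) of \cite{RS}.

Topological graphs \cite{Kat1} and topological quivers \cite{MT}
provide a large class of $C^*$-algebras whose ideals and $K$-theory
can be read from the underlying data. Katsura, Muhly, Sims and
Tomforde \cite{KMST} used them to find the gauge-invariant ideals and
the $K$-groups of ultragraph algebras. Their answers also show the
limits of discrete data: the vertex space is totally disconnected and
$K_1$ is free. One would like to know what can be reached with general
vertex spaces. For simple purely infinite algebras this was settled by
Katsura \cite{Kat4}, who obtained every Kirchberg algebra that
satisfies the UCT; see also \cite{Sp}.

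The question is part of the existence problem for the diagonals of
Kumjian \cite{Ku1} and the Cartan subalgebras of Renault \cite{Re2}.
Barlak and Li \cite{BL} showed that a separable nuclear $C^*$-algebra
with a Cartan subalgebra satisfies the UCT. Conversely, Li \cite{XLi}
found a Cartan subalgebra in every classifiable simple $C^*$-algebra,
and Evington and Sibbel \cite{ES1,ES2} have recently found a
$C^*$-diagonal. These existence theorems rest on a description of the
range of the Elliott invariant, which is then exhausted by examples.

Without simplicity, the algebras we consider are classified by
Kirchberg's theorem \cite{Ki,Ga2}, but the invariant is an object of
Kasparov theory over the primitive ideal space $X$. For finite $X$ the
$K$-theoretic range of graph algebras is described in \cite{ABK}. For
general $X$ the closest results that we know concern the case in which
all $K$-theory vanishes. Kirchberg and R{\o}rdam \cite{KR2} found an
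abelian subalgebra of $A\otimes\cO_2$ that separates ideals, and
Harnisch and Kirchberg \cite{HK} used it to build a Cuntz--Pimsner
algebra with primitive ideal space $X$. Their correspondence comes from
completely positive maps and does not supply a Cartan subalgebra.

We have two difficulties to overcome. The first is $K$-theoretic.
Rosenberg and Schochet \cite{RS} showed that the algebras in their
bootstrap class are $KK$-equivalent to commutative algebras. Over $X$
this is false (Example~\ref{ex:twist}). We show that it becomes true
with continuous-trace algebras (Theorem~\ref{thm:CT}). The reason is
Snaith's theorem \cite{Sn}, which constructs $K$-theory from line
bundles and the Bott map. The second difficulty is topological. The
spectrum of the continuous-trace algebra must be mapped into a
Hausdorff space over $X$ with so many locally defined self-maps that
its only hereditary open sets are those coming from $X$. We obtain this
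space from a self-similar tower of finite graphs
(Theorem~\ref{thm:pres}).

In contrast with the simple purely infinite case, the twist cannot be
omitted. We work with stable algebras, and we do not decide whether a
unital algebra in the same class has a diagonal before it is
stabilized.

\vskip0.5em

Section~\ref{sec:prelim} fixes notation and records the results we
need on $C^*$-algebras over a space. In Section~\ref{sec:graph} we
define twisted topological graphs and analyze the algebras of a special
class of them, and in Section~\ref{sec:tower} we construct the graphs.
Sections~\ref{sec:thin} and~\ref{sec:CT} produce the continuous-trace
algebras, and Section~\ref{sec:main} contains the main theorem.

\section{$C^*$-algebras over a space and their $E$-theory}
\label{sec:prelim}

Ideals are closed and two-sided, and homomorphisms preserve adjoints.
We write $\K$ for the compact operators on $\ell^2$, and we put
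$S^k=C_0(\R^k)$ and $S^kD=S^k\otimes D$. Compact sets need not be
closed or Hausdorff. The interior of $T$ is $T^\circ$.

Let $C\subset B$ be an abelian $C^*$-subalgebra that contains an
approximate unit and is the range of a faithful conditional
expectation. A \emph{normalizer} is an element $b$ with
$bCb^*\cup b^*Cb\subset C$. One calls $C$ a \emph{Cartan subalgebra} if
it is maximal abelian and its normalizers generate $B$, and a
\emph{$C^*$-diagonal} if the kernel of the expectation is the closed
span of the normalizers of square zero. Separable Cartan pairs are of
the form $C_0(G^{(0)})\subset C^*_r(G,\Sigma)$ for twisted Hausdorff
\'etale groupoids, and the diagonals are those for which $G$ is
principal \cite{Ku1,Re2}. We say that $C$ \emph{separates ideals} if
$J\mapsto J\cap C$ is injective on the ideals of $B$.

Throughout, $X$ is a non-empty second countable space in which every
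point has a base of compact neighborhoods, and $X$ is \emph{sober}. This
means that $X$ is $T_0$ and that every completely prime filter of open
sets is the neighborhood filter of a point. (A filter is completely
prime if it contains a member of every family whose union it contains.)
The primitive ideal space of a non-zero separable $C^*$-algebra has
these properties. We fix finite lattices
$\cL_0\subset\cL_1\subset\cdots$ of open sets, containing $\emptyset$
and $X$, whose union $\cL$ is a base. We write $O_n(x)$ for the
smallest member of $\cL_n$ containing $x$.

\begin{lemma}\label{lem:point}
Let $T_0\supset T_1\supset\cdots$ be subsets of $X$. Suppose that for
all $k$ and $n$ there are an index $m$, a compact set $F$ and a point
$x\in T_k$ with $T_m\subset F\subset T_k$ and $T_m\subset O_n(x)$. Then
there is a unique point of $X$ whose open neighborhoods are the open
sets that contain some $T_k$.
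\end{lemma}

\begin{proof}
These open sets form a filter, and we check that it is completely
prime. If $T_k\subset\bigcup_aU_a$, then some $T_{k'}$ is covered by
finitely many members of $\cL$, each contained in some $U_a$. They
belong to some $\cL_n$. If $x\in T_{k'}$ and $T_m\subset O_n(x)$, then
$T_m$ lies in one of them.
\end{proof}

A \emph{$C^*$-algebra over} a space $Y$ is a $C^*$-algebra $B$ with a
continuous map $\Prim B\to Y$. Each open $U\subset Y$ then determines
an ideal $B(U)$. A homomorphism is \emph{equivariant} if it maps $B(U)$
into $B'(U)$ for all $U$. For second countable $Y$ and separable $B$
and $B'$, Dadarlat and Meyer \cite{DM} define groups $E_*(Y;B,B')$
using asymptotic morphisms that asymptotically map each $B(U)$ into
$B'(U)$. We use the following results.

\begin{enumerate}
\item[(E1)] These groups have a composition product and are homotopy
invariant, stable and Bott periodic. An extension that is exact over
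every open set gives six-term sequences in both variables. The map
$E_0(Y;\varinjlim B_n,B')\to\varprojlim E_0(Y;B_n,B')$ is surjective
for every inductive sequence over $Y$ \cite[Section~2]{DM}.
\item[(E2)] A class in $E_0(Y;B,B')$ is invertible if and only if its
image in $E_0(B(U),B'(U))$ is invertible for every open $U$
\cite[Section~3]{DM}. We then say that $B$ and $B'$ are
\emph{$E(Y)$-equivalent}.
\item[(E3)] Let $A$ and $B$ be stable, separable, nuclear,
$\cO_\infty$-stable algebras over $X$ such that $\Prim A\to X$ and
$\Prim B\to X$ are homeomorphisms. If they are $E(X)$-equivalent, then
they are $KK(X)$-equivalent \cite{Ga1}, and hence isomorphic
\cite{Ki,Ga2}.
\end{enumerate}

A positive element $a\in D$ is \emph{abelian} if $aDa$ is commutative,
that is, if $a$ has rank at most one in every irreducible
representation. The algebra $D$ has continuous trace if and only if its
spectrum is Hausdorff and its abelian elements generate it as an ideal.
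The stable separable algebras with continuous trace are the section
algebras of locally trivial bundles with fiber $\K$ over second
countable locally compact Hausdorff spaces \cite[Chapter~5]{RW}.

\section{Twisted topological graphs and their $C^*$-algebras}
\label{sec:graph}

We follow the edge-direction convention of \cite{KMST}.

\begin{definition}
A \emph{topological graph} $\Gamma=(\Gamma^0,\Gamma^1,r,s)$ consists of
second countable locally compact Hausdorff spaces $\Gamma^0$ and
$\Gamma^1$, a local homeomorphism $r\colon\Gamma^1\to\Gamma^0$ and a
continuous map $s\colon\Gamma^1\to\Gamma^0$. A \emph{twist} is a
locally trivial bundle $\cD$ over $\Gamma^0$ with fiber $\K$, together
with an isomorphism $\tau\colon s^*\cD\to r^*\cD$.
\end{definition}

Let $D$ be the section algebra of $\cD$. The compactly supported
sections of $r^*\cD$ complete to a correspondence $\cE$ over $D$, with
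\[
(d\xi d')(e)=\tau_e\big(d(s(e))\big)\xi(e)d'(r(e)),\qquad
\langle\xi,\eta\rangle(v)=\sum_{r(e)=v}\xi(e)^*\eta(e).
\]
We write $C^*(\Gamma,\tau)$ for its Cuntz--Pimsner algebra in the sense
of \cite{KatC}. The trivial twist gives $C^*(\Gamma)\otimes\K$. If only
$\cD$ is trivial, then $\tau$ determines a line bundle over $\Gamma^1$,
which is the kind of twist studied in \cite{HLi}.

\begin{definition}
A \emph{presentation} of $X$ consists of a second countable locally
compact Hausdorff space $P$, a continuous map $\pi\colon P\to X$, and
countably many continuous maps $g_i\colon N_i\to P$ on open sets
$N_i\subset P$, such that
\begin{enumerate}
\item $\pi\circ g_i=\pi$ on $N_i$ for all $i$; and
\item $U\mapsto\pi^{-1}(U)$ is a bijection from the open subsets of $X$
to the hereditary open subsets of $P$.
\end{enumerate}
Here $W$ is \emph{hereditary} if $g_i^{-1}(W)\subset W$ for all $i$.
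\end{definition}

For the rest of this section fix a presentation, and a stable separable
continuous-trace algebra $D_0$ with spectrum $P$. We regard $D_0$ as an
algebra over $X$, and we build a twisted graph from it. We make the
Cuntz--Pimsner algebra equal to the Toeplitz algebra by repeating edges
infinitely often, as in \cite{Ku2,HK}. We also multiply by a minimal
system to remove isotropy, a device borrowed from the simple case
\cite{BCSS,ES1,PGM}.

By \cite{DPS} there is a minimal homeomorphism $\zeta$ of an infinite
compact metric space $Z$ such that $\C\to C(Z)$ is a $KK$-equivalence.
Put $\Gamma^0=P\times Z$ and $D=D_0\otimes C(Z)$. Replace each $g_i$ by
its restrictions to the members of a countable open cover, so that the
bundle of $D_0$ is trivial over $N_i$ and over $g_i(N_i)$. This does
not change the hereditary sets. Let $\{h_i\}_{i\in I}$ consist of the
maps $g_i\times\zeta$ and of a sequence of copies of $\id_P\times\zeta$.
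Let $\Gamma^1$ be the disjoint union of their domains, with $r$ the
inclusion and $s=h_i$ on the $i$th piece. Define $\tau$ by local
trivializations for the maps $g_i\times\zeta$, and by the identity for
the copies of $\id_P\times\zeta$. If the bundle of $D_0$ is trivial,
take the trivial twist. Put $B=C^*(\Gamma,\tau)$.

We have $\cE=\bigoplus_i\cE_i$, and the left action is nondegenerate.
Because of the repeated summands, no non-zero element of $D$ acts
compactly. So $B$ is the Toeplitz algebra of $\cE$. It is separable and
nuclear, and it acts faithfully on the Fock module
$\bigoplus_\mu\cE_\mu$ \cite{KatC}. Here $\mu$ runs over the finite
words in $I$, $\cE_\mu=\cE_{\mu_1}\otimes_D\cdots\otimes_D\cE_{\mu_k}$
and $\cE_\emptyset=D$. The products $T_\xi T_\eta^*$ of creation and
annihilation operators, with $\xi\in\cE_\mu$ and $\eta\in\cE_\nu$, span
a dense subspace of $B$. Let $\Phi\colon B\to D$ be the compression to
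$\cE_\emptyset$.

Let $\vartheta$ be the automorphism of $D$ given by composition with
$\id_P\times\zeta$. The copies of this map give isometries
$t_1,t_2,\ldots$ in the multiplier algebra $M(B)$, with orthogonal
ranges and $dt_n=t_n\vartheta(d)$ for $d\in D$. Checking on the
spanning elements, we find that
\begin{equation}\label{eq:compress}
\lim_{m,n\to\infty}\big\|t_m^*bt_n-\delta_{m,n}\vartheta(\Phi(b))\big\|=0
\qquad(b\in B).
\end{equation}

\begin{lemma}\label{lem:ideals}
For open $U\subset X$ let $B(U)$ be the ideal generated by $D(U)$. Then
$U\mapsto B(U)$ is an order isomorphism onto the lattice of all ideals
of $B$, and $D(U)\to B(U)$ is invertible in $E$-theory.
\end{lemma}

\begin{proof}
Call an ideal $I_0$ of $D$ invariant if
$\langle\cE,I_0\cE\rangle\subset I_0$. This says that its spectrum $W$
satisfies $h_i^{-1}(W)\subset W$ for all $i$. As $\zeta$ is minimal,
$W$ is then a product $W_0\times Z$ with $W_0$ hereditary. So the
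invariant ideals are exactly the $D(U)$. Each is fixed by $\vartheta$.

By the universal property, $B/B(U)$ is the Toeplitz algebra of the
correspondence $\cE/\cE D(U)$ over $D/D(U)$. Its Fock representation is
faithful. Hence $B(U)\cap D=D(U)$ and
\begin{equation}\label{eq:ideal}
B(U)=\{b\in B:\Phi(x^*by)\in D(U)\text{ for all }x,y\in B\}.
\end{equation}
If $J$ is any ideal of $B$, then $J\cap D$ is invariant, so it equals
some $D(U)$. By \eqref{eq:compress} we have $\Phi(J)\subset D(U)$, and
\eqref{eq:ideal} gives $J=B(U)$.

The inclusions $D\to B$ and $D/D(U)\to B/B(U)$ are $KK$-equivalences
\cite[Theorem~4.4]{Pi}, and the last assertion follows from the five
lemma.
\end{proof}

\begin{lemma}\label{lem:spi}
The algebra $B$ is stable and $\cO_\infty$-stable.
\end{lemma}

\begin{proof}
It is stable because the stable subalgebra $D$ contains an approximate
unit for it. By \cite[Theorem~8.6]{KR1} it remains to show that $B$ is
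strongly purely infinite. For this it suffices, given $a_1,a_2\ge0$ and
$c$ in $B$, to find $x_1,x_2$ with $x_k^*a_kx_k$ arbitrarily close to
$a_k$ and $x_1^*cx_2$ arbitrarily small.

By Lemma~\ref{lem:ideals}, \eqref{eq:ideal} and polarization, $a_k$
lies in the ideal generated by the positive elements
$\vartheta(\Phi(y^*a_ky))$. So it is close to a finite sum
$\sum_jz_{kj}^*\vartheta(\Phi(y_{kj}^*a_ky_{kj}))z_{kj}$. By
\eqref{eq:compress} we may take $x_k=\sum_jy_{kj}t_{n(k,j)}z_{kj}$,
with the indices $n(k,j)$ large and distinct.
\end{proof}

\begin{lemma}\label{lem:diag}
The algebra $B$ has a $C^*$-diagonal.
\end{lemma}

\begin{proof}
Choose abelian elements $a_1,a_2,\ldots$ that generate $D$ as an ideal,
each listed infinitely often. As $D$ is stable, the Hilbert module
$\bigoplus_n\overline{a_nD}$ is isomorphic to $D$ \cite[Chapter~7]{La}.
This gives orthogonal projections $e_n\in M(D)$ with strict sum $1$ and
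with $e_nDe_n$ commutative.

For $v\in\Gamma^0$ let $H_v$ be the corresponding irreducible
$D$-module. Then $B$ acts faithfully on
$\bigoplus_{\mu,v}\cE_\mu\otimes_DH_v$. By induction on the length
$|\mu|$, each summand is zero or an irreducible $D$-module. So the
subspaces $L(n,\mu,v)=e_n\cE_\mu\otimes_DH_v$ have dimension at most
one. Let $\Delta$ be the faithful expectation onto the operators that
are diagonal for this decomposition, and let $C$ be the algebra of
diagonal operators in $B$. It contains $\bigoplus_ne_nDe_n$, and hence
an approximate unit for $B$.

The elements $b=T_\xi T_\eta^*$ with $\xi\in e_n\cE_\mu$ and
$\eta\in e_m\cE_\nu$ span a dense subspace. Such an element maps
$L(m,\nu\lambda,v)$ into $L(n,\mu\lambda,v)$ for every word $\lambda$
and every $v$, and vanishes on the other lines. So it normalizes $C$.
It lies in $C$ if $(n,\mu)=(m,\nu)$, and otherwise $\Delta(b)=0$. Thus
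$\Delta$ restricts to an expectation $B\to C$, whose kernel is the
closed span of the elements $b$ with $(n,\mu)\ne(m,\nu)$.

Take such an element and put $k=|\mu|-|\nu|$. If $k=0$, then
$\langle\eta,\xi\rangle=0$ and $b^2=0$. If $k\ne0$, then $\zeta^k$ has
no fixed point, so $Z$ has a finite partition of unity consisting of
functions $f$ with $f\cdot(f\circ\zeta^k)=0$. Since
$fb=b(f\circ\zeta^k)$, each $fb=T_{f\xi}T_\eta^*$ is a normalizer of
square zero, and their sum is $b$.
\end{proof}

The three lemmas and (E2) give the following.

\begin{proposition}\label{prop:B}
The algebra $B=C^*(\Gamma,\tau)$ is stable, separable, nuclear and
$\cO_\infty$-stable, and it has a $C^*$-diagonal. Its ideals are
generated by their intersections with $D$, and so are gauge-invariant.
We have $\Prim B\cong X$, and $B$ is $E(X)$-equivalent to $D_0$.
\end{proposition}

\section{Charts and presentations}\label{sec:tower}

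Let $Q$ be a second countable locally compact Hausdorff space and let
$\rho\colon Q\to X$ be continuous. In this section we factor $\rho$
through a presentation of $X$. Until the proof of
Theorem~\ref{thm:pres} we assume that $X$ and $Q$ are compact, and we
fix a metric on $Q$. We also fix compact sets $F_0,F_1,\ldots$ in $X$
that include a neighborhood base at every point.

\begin{definition}
A \emph{chart} is a finite directed graph $G$ with a non-empty compact
\emph{label} $\Lambda_v\subset X$ at each vertex, such that
\begin{equation}\label{eq:chart}
\Lambda_v\subset\bigcup_{s(e)=v}\Lambda_{r(e)}^\circ\qquad(v\in G^0).
\end{equation}
\end{definition}

We give the geometric realization $|G|$ the path metric $d$ in which
edges have length one. For $t\in|G|$ put $\Lambda(t)=\Lambda_{r(e)}$ if
$t$ is interior to an edge $e$, and
$\Lambda(t)=\bigcup_{s(e)=t}\Lambda_{r(e)}$ if $t$ is a vertex. Then
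$\Lambda_v\subset\Lambda(v)$, and $\Lambda(t')\subset\Lambda(t)$ for
all $t'$ near $t$.

We define charts $G_n$ recursively. Let $G_0$ have one vertex, labeled
$X$, and one loop. Given $G_n$, we choose a finite set $J_n$ of
\emph{types}. A type $j$ comes with a point $x_j\in X$, a compact
neighborhood $\Lambda_j$ of $x_j$ contained in the open set
\[
U_j:=O_n(x_j)\cap\bigcap\{\Lambda_v^\circ:v\in G_n^0,\
x_j\in\Lambda_v^\circ\},
\]
and a closed, possibly empty, set $Q_j\subset Q$. We require:
\begin{enumerate}
\item[(a)] if $F$ is one of $F_0,\ldots,F_n$ or a label of $G_n$, then
$F\subset\bigcup\{\Lambda_j^\circ:x_j\in F\}$;
\item[(b)] the $Q_j$ cover $Q$ and have diameter at most $2^{-n}$, and
$x_j\in\rho(Q_j)\subset\Lambda_j^\circ$ whenever $Q_j\ne\emptyset$;
\item[(c)] if $n\ge1$, $i\in J_{n-1}$ and $Q_i\cap Q_j\ne\emptyset$,
then $x_j\in\Lambda_i^\circ$.
\end{enumerate}
By compactness, finitely many types with $Q_j=\emptyset$ give (a). For
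(b), take $x_j=\rho(q)$, let $Q_j$ be a small closed ball about $q$, and
select finitely many $q$. Condition (c) holds if these balls are small
enough, since $Q_i$ is a compact subset of the open set
$\rho^{-1}(\Lambda_i^\circ)$.

For each $j\in J_n$ we also choose a finite family $\cS_j$ of compact
subsets of $U_j$ whose interiors cover $\Lambda_j$. We take each
$L\in\cS_j$ to be a neighborhood of a point $y_L$, so small that
\begin{equation}\label{eq:L}
j'\in J_n\text{ and }y_L\in\Lambda_{j'}^\circ
\quad\Longrightarrow\quad L\subset\Lambda_{j'}^\circ.
\end{equation}
It is important that $\cS_j$ depends only on $j$.

Call $j$ \emph{available} at $v\in G_n^0$ if $x_j\in\Lambda_v^\circ$.
Then $U_j\subset\Lambda_v$. The graph $G_{n+1}$ consists of:
\begin{itemize}
\item a \emph{principal vertex} $(v,j)$, labeled $\Lambda_j$ and
carrying one loop, whenever $j$ is available at $v$;
\item a \emph{midpoint} $(e,j,L,j')$, labeled $L$, with one edge from
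$(s(e),j)$ and one edge to $(r(e),j')$, whenever $e\in G_n^1$, these
two principal vertices exist, $L\in\cS_j$ and
$L\subset\Lambda_{j'}^\circ$.
\end{itemize}
Let $f\colon|G_{n+1}|\to|G_n|$ send $(v,j)$ and its loop to $v$, and
send the two-edge path through $(e,j,L,j')$ linearly onto $e$. Then
$d(f(t),f(t'))\le d(t,t')/2$.

\begin{lemma}\label{lem:chart}
\begin{enumerate}
\item If $v\in G_n^0$ and $x\in\Lambda_v$, there are an edge $e$ from
$v$ and a principal vertex $(r(e),j')$ with $x\in\Lambda_{j'}^\circ$.
\item For every principal vertex $(v,j)$ and every $L\in\cS_j$ there is
an edge from $(v,j)$ to a midpoint labeled $L$. Hence $G_{n+1}$ is a
chart.
\item For every $t\in|G_{n+1}|$ there is $j\in J_n$ with
$\Lambda(t)\subset U_j\subset\Lambda(f(t))$. If $t$ is a principal
vertex, we may take $j$ to be its type.
\end{enumerate}
\end{lemma}

\begin{proof}
By (a) there is $j'$ with $x\in\Lambda_{j'}^\circ$ and
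$x_{j'}\in\Lambda_v$, and \eqref{eq:chart} gives $e$. This proves (1).
For (2), apply (1) to $y_L\in U_j\subset\Lambda_v$ and use
\eqref{eq:L}. For (3), take $j$ if $t$ lies on the loop at $(v,j)$, and
take $j'$ if $t$ is interior to the path through $(e,j,L,j')$.
\end{proof}

Let $Y=\varprojlim|G_n|$, and write its points as $p=(p_n)$. By
Lemma~\ref{lem:chart}(3) the sets $\Lambda(p_n)$ satisfy the hypothesis
of Lemma~\ref{lem:point}. So there is $\pi(p)\in X$ such that, for open
$U$,
\begin{equation}\label{eq:pi}
\pi(p)\in U\iff\Lambda(p_n)\subset U\text{ for some }n.
\end{equation}
This shows that $\pi\colon Y\to X$ is continuous. Also
$\pi(p)\in\Lambda(p_n)$ for all $n$, because the sets $U_j$ in
Lemma~\ref{lem:chart}(3) are open.

For $u\in G_n^0$ let $N_u$ be the open set of all $p\in Y$ such that
$p_{n+1}$ is at distance less than $1$ from a principal vertex whose
type is available at $u$.

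\begin{lemma}\label{lem:move}
There is a continuous map $g_u\colon N_u\to Y$ with $\pi\circ g_u=\pi$
and $d(g_u(p)_n,u)\le1/2$. For $m>n$ the point $g_u(p)_m$ depends only
on $p_m$, and if $p_m$ is a principal vertex, then $g_u(p)_m$ is one of
the same type. If $p_{n+1}$ is a principal vertex, then $g_u(p)_n=u$.
\end{lemma}

\begin{proof}
Let $w=(v,j)$ be a principal vertex of $G_{n+1}$ with $j$ available at
$u$, and let $H$ be the subgraph formed by the edges at $w$. Define a
graph morphism $g\colon H\to G_{n+1}$ as follows. Send $w$, and every
midpoint with an edge to $w$, to $(u,j)$, and send the edges of $H$
among these vertices to the loop at $(u,j)$. Every other edge of $H$
goes from $w$ to a midpoint with a label $L\in\cS_j$. Send it to an
edge from $(u,j)$ to a midpoint labeled $L$, which exists by
Lemma~\ref{lem:chart}(2). Then $\Lambda_z\subset\Lambda_{g(z)}$ for all
vertices $z$ of $H$.

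Now let $g\colon H\to G_m$ be any morphism with this last property,
defined on a subgraph of $G_m$. A type available at $z$ is available at
$g(z)$. So
\[
(z,i)\mapsto(g(z),i),\qquad(e,i,L,i')\mapsto(g(e),i,L,i')
\]
defines a label-preserving morphism from the subgraph $f^{-1}(H)$ to
$G_{m+1}$, which commutes with $f$. It preserves the sets $\Lambda(t)$,
since by Lemma~\ref{lem:chart}(2) these do not depend on $z$ or $e$.
Iterating, we get a continuous map from $\{p:p_{n+1}\in|H|\}$ to $Y$
that preserves $\pi$. The open unit balls about the vertices $w$ are
disjoint, so the restrictions of these maps combine to give $g_u$.
\end{proof}

We next glue copies of $Q$ into $Y$.

\begin{definition}
For $q\in Q$, we say that $p\in Y$ \emph{follows $q$ after $m$} if for
every $n>m$ the point $p_n$ is a principal vertex whose type $j$
satisfies $q\in Q_j$. We write $p\sim p'$ if $p=p'$, or if there are
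$m$ and $q$ such that $p_m=p'_m$ and both points follow $q$ after $m$.
\end{definition}

By (b), the point $q$ is determined by $p$. If $p$ follows $q$ after
$m$ and $p'\sim p$, then $p'$ also follows $q$ after $m$, because
agreement at one level implies agreement at all lower levels. It
follows that $\sim$ is transitive. For fixed $m$ the pairs in the
definition form a closed set, since $Q$ is compact, and these sets
approach the diagonal as $m\to\infty$. So $\sim$ is a closed
equivalence relation, and $P:=Y/{\sim}$ is compact and metrizable.

\begin{lemma}\label{lem:glue}
The map $\pi$ descends to $P$, and there is a continuous map
$\iota\colon Q\to P$ with $\pi\circ\iota=\rho$. Each $g_u$ induces a
continuous map $\bar g_u$ into $P$ on the open set of classes contained
in $N_u$.
\end{lemma}

\begin{proof}
Suppose that $p$ follows $q$. Then $\rho(q)\in\Lambda(p_n)$ for all
large $n$, so every neighborhood of $\pi(p)$ contains $\rho(q)$.
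Conversely, let $\rho(q)\in U\in\cL$. For large $n$ the type $j$ of
$p_{n+1}$ has $x_j\in\rho(Q_j)\subset U$, so
$\Lambda(p_{n+1})\subset O_n(x_j)\subset U$. Hence $\pi(p)=\rho(q)$,
and $\pi$ descends.

By (b) and (c), for each $q$ there are points that follow $q$ after
$0$. They lie in a single class $\iota(q)$. The graph of $\iota$ is the
image of a closed subset of $Q\times Y$, so $\iota$ is continuous.

Let $u\in G_n^0$, and let $p,p'\in N_u$ be related through $m$ and $q$.
By Lemma~\ref{lem:move} their images are related through $\max(m,n)$
and $q$. The last assertion follows, since $Y\to P$ is a closed map.
\end{proof}

\begin{proposition}\label{prop:pres}
The space $P$, with $\pi$ and the maps $\bar g_u$, is a presentation
of $X$.
\end{proposition}

\begin{proof}
The sets $\pi^{-1}(U)$ are hereditary because $\pi\circ\bar g_u=\pi$.
Let $W\subset Y$ be the preimage of a hereditary open subset of $P$.
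Call $v\in G_n^0$ \emph{deep} if $W$ contains every $p$ with
$d(p_n,v)\le2$. If $v$ is deep, so is every principal vertex over $v$
or over a neighbor of $v$, because $f$ halves distances. By
Lemma~\ref{lem:chart}(1) the open sets
\[
V_n=\bigcup\{\Lambda_v^\circ:v\in G_n^0\text{ is deep}\}
\]
therefore increase. Let $V$ be their union. We claim that
$W=\pi^{-1}(V)$.

Let $p\in W$. As $W$ is open and $f$ halves distances, for large $n$
every vertex within distance $2$ of $p_n$ is deep. By \eqref{eq:chart}
the interiors of their labels cover $\Lambda(p_n)$. So $\pi(p)\in V$.

Conversely, let $\pi(p)\in V$. By \eqref{eq:pi} there is $k$ with
$\Lambda(t)\subset V_k$ for all $t$ near $p_k$. By
Lemma~\ref{lem:chart}(3), for large $n$ we then have
$\Lambda_v\subset V_k\subset V_n$ for every vertex $v$ within distance
$1$ of $p_n$. The map $f$ never sends a midpoint to a vertex, so there
are arbitrarily large $n$ for which $p_{n+1}$ is not a midpoint. For
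such $n$ it is at distance less than $1$ from a principal vertex
$(v,j)$. Then $x_j\in\Lambda_v\subset V_n$, so $j$ is available at a
deep vertex $u\in G_n^0$. Thus $p\in N_u$ and $g_u(p)\in W$. If the
class of $p$ is a singleton, then $p\in W$ by heredity.

Otherwise the whole class follows some $q$ after some $m$, and we may
take $n\ge m$. Then $p_{n+1}=(v,j)$ and $q\in Q_j$. The vertex
$u'=(u,j)$ is deep, and by (c) every $j'\in J_{n+1}$ with $q\in Q_{j'}$
is available at $u'$. So the class of $p$ is contained in $N_{u'}$.
Since $g_{u'}(p)\in W$, we again get $p\in W$. This proves the claim.

It remains to show that $\pi^{-1}(U)\subset\pi^{-1}(U')$ implies
$U\subset U'$ for open sets. Let $x\in U$. Choose $k$, a set $F$ among
$F_0,\ldots,F_k$, and $O\in\cL_k$, with $x\in F\subset O\subset U$. Put
$R_k=G_k^0$, and let $R_{n+1}$ consist of the principal vertices
$(v,j)$ with $v\in R_n$ and $x_j\in F$. The interiors of the labels of
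$R_n$ cover $F$. This holds for $n=k$ by Lemma~\ref{lem:chart}(1), and
then for all $n$ by (a). Since the label of $(v,j)$ lies in that of
$v$, K\"onig's lemma gives $p\in Y$ with $p_n\in R_n$ and
$x\in\Lambda_{p_n}$ for all $n\ge k$. Then $\Lambda(p_{k+1})\subset O$,
so $\pi(p)\in U$. Hence $\pi(p)\in U'$, and $x\in U'$ by \eqref{eq:pi}.
\end{proof}

\begin{theorem}\label{thm:pres}
Let $Q$ be a second countable locally compact Hausdorff space and let
$\rho\colon Q\to X$ be continuous. Then there are a presentation
$\pi\colon P\to X$ and a continuous map $\iota\colon Q\to P$ with
$\pi\circ\iota=\rho$.
\end{theorem}

\begin{proof}
Adjoin to $X$ a point whose only neighborhood is the whole space. The
result $X^+$ is compact and satisfies our standing assumptions, and
$\rho$ extends to a continuous map from the one-point compactification
of $Q$ to $X^+$. Apply Lemma~\ref{lem:glue} and
Proposition~\ref{prop:pres} to this map, and restrict everything to the
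open set $\pi^{-1}(X)$.
\end{proof}

\section{Thin homomorphisms and $K$-groups}\label{sec:thin}

Mapping cones and inductive limits do not preserve continuous trace in
general. We now single out homomorphisms for which they do, and show
that there are enough of them to represent $E$-theory.

\begin{definition}
A homomorphism $\phi\colon D\to D'$ of continuous-trace algebras is
\emph{thin} if, for every irreducible representation $\sigma$ of $D'$,
the representation $\sigma\circ\phi$ is zero or is irreducible on its
essential subspace.
\end{definition}

Surjections and inclusions of ideals are thin, and so are composites
and tensor products of thin maps. A thin map sends abelian elements to
abelian elements, and the images of orthogonal ideals generate
orthogonal ideals. The mapping cone of $\phi$ is
\[
C_\phi=\{(a,f)\in D\oplus C_0([0,1),D'):f(0)=\phi(a)\}.
\]
It is an extension of $D$ by the ideal $SD'$.

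\begin{lemma}\label{lem:CT}
Mapping cones of thin homomorphisms have continuous trace. So do
inductive limits of sequences of thin homomorphisms.
\end{lemma}

\begin{proof}
The abelian elements of $SD'$, and the elements $(a,(1-t)\phi(a))$ with
$a$ abelian, are abelian and generate $C_\phi$ as an ideal. The
coordinate $t$ is a central multiplier, and the spectrum is Hausdorff
over $t>0$. Two points over $t=0$ are separated by orthogonal ideals
$I_1,I_2$ of $D$. If $I_k'$ is the ideal generated by $\phi(I_k)$, the
cones of $I_k\to I_k'$ are orthogonal ideals that separate them.

In a limit $\varinjlim D_n$, abelian elements of $D_n$ remain abelian,
and orthogonal ideals of $D_n$ generate orthogonal ideals. So the
preimage in $D_n$ of a primitive ideal is prime, and hence primitive,
for large $n$. Distinct primitive ideals have distinct preimages for
large $n$, and are therefore separated by orthogonal ideals.
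\end{proof}

We enlarge $X$ so that each member of $\cL$ becomes the smallest
neighborhood of a point. Let $\Omega$ be the set of non-empty subsets
of $\cL$ that are closed upwards and under finite intersections. The
sets $[U]=\{\omega:U\in\omega\}$, $U\in\cL$, form a base for a second
countable sober topology. The map $x\mapsto\{U:x\in U\}$ embeds $X$ in
$\Omega$, and $[U]\cap X=U$. For an algebra $B$ over $\Omega$ we
abbreviate $B([U])$ to $B(U)$. For algebras over $X$ we have
$E_*(\Omega;B,B')=E_*(X;B,B')$, since both groups are defined by the
same pairs of ideals.

Let $S^k_U$ be $S^k$ placed at the point $\{V\in\cL:U\subset V\}$. An
equivariant homomorphism $S^k_U\to B$ is just a homomorphism
$S^k\to B(U)$. The same holds for asymptotic morphisms, up to
equivalence, and so
\begin{equation}\label{eq:cell}
E_*(\Omega;S^k_U,B)=K_{*+k}(B(U)).
\end{equation}

\begin{definition}
Let $\cM\subset\cL$. An algebra over $\Omega$ is \emph{$\cM$-cellular}
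if it is obtained from $0$ by finitely many of the operations
$D\mapsto SD$, $D\mapsto D\otimes\K$ and $D\mapsto C_\alpha$, where
$\alpha\colon S^k_U\to D$ is thin and equivariant and $U\in\cM$.
\emph{Cellular} means $\cL$-cellular.
\end{definition}

A cellular algebra $D$ is separable and has continuous trace. Each
point $\sigma$ of its spectrum comes from one of the cells $S^k_U$, and
we call $\ell(\sigma)=U$ its \emph{label}. The spectrum of $D(V)$ is
$\{\sigma:\ell(\sigma)\subset V\}$. A thin map $\phi$ between such
algebras is equivariant exactly when
$\ell(\sigma)\subset\ell(\sigma\circ\phi)$ whenever
$\sigma\circ\phi\ne0$.

We use Bott periodicity and stability to regard a homomorphism
$S^kD\to S^lD'\otimes\K$ as a class from $D$ to $D'$. Sign conventions
do not matter, because reflection in a coordinate is thin.

Let $\beta\in\pi_2^s(\C P^\infty_+)$ be the class of
$\C P^1\subset\C P^\infty$ in the reduced summand of stable homotopy.
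Snaith's theorem \cite{Sn} says that the ring $\pi^s_*(\C P^\infty_+)$,
with the product induced by the tensor product of line bundles,
satisfies
\begin{equation}\label{eq:snaith}
\pi_*^s(\C P^\infty_+)[\beta^{-1}]=\Z[\beta,\beta^{-1}].
\end{equation}
The spaces in the next proof are the rank-one parts of Segal's model
for connective $K$-theory \cite{Se}.

\begin{lemma}\label{lem:snaith}
Let $F=D(U)$, where $D$ is cellular and $U\in\cL$.
\begin{enumerate}
\item For all large $k$ there is a thin $KK$-equivalence
$S^k\to S^{k+2}\otimes\K$.
\item Every element of $K_0(F)$ or $K_1(F)$ is the class of a thin map
$S^k\to S^lF\otimes\K$.
\item If a thin map $\phi\colon S^k\to F\otimes\K$ has class zero,
there is a thin $KK$-equivalence $c\colon S^i\to S^j\otimes\K$ such
that $c\otimes\phi$ is homotopic to zero through thin maps.
\end{enumerate}
\end{lemma}

\begin{proof}
For any continuous-trace algebra $F$, let $\Theta_k(F)$ be the space of
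thin maps $S^k\to F\otimes\K$, with the point-norm topology and base
point $0$. Then $\pi_l\Theta_k(F)$ is the set of thin homotopy classes
of thin maps $S^k\to S^lF\otimes\K$. For $n\in\Z$ put
\[
h_n(F)=\varinjlim_k\pi_{n+k}\Theta_k(F),
\]
where the connecting maps tensor with $\id_{S^1}$. Taking classes gives
natural homomorphisms $\kappa\colon h_n(F)\to K_n(F)$. The tensor
product makes $h_*(\C)$ a graded ring and $h_*(F)$ a module over it,
naturally for thin maps, and $\kappa$ is multiplicative. We have
$h_n(SF)=h_{n+1}(F)$ and $h_n(F\otimes\K)\cong h_n(F)$.

Let $\alpha\colon F'\to F$ be thin. Thinness is tested one irreducible
representation at a time, so $\Theta_k(C_\alpha)$ is the homotopy fiber
of $\Theta_k(F')\to\Theta_k(F)$. Hence $h_*$ takes the Puppe sequence
of $\alpha$ to a long exact sequence, which $\kappa$ maps to the
corresponding sequence in $K$-theory.

A non-zero element of $\Theta_k(\C)$ has the form $a\mapsto a(t)e$,
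where $t\in\R^k$ and $e$ lies in the space
$\mathbb P\simeq\C P^\infty$ of rank-one projections. This gives a
continuous bijection $(\R^k)^+\wedge\mathbb P_+\to\Theta_k(\C)$. The
two topologies differ only at the base point, and collapsing a
neighborhood of infinity in $(\R^k)^+$ gives a homotopy inverse. These
bijections respect suspension and tensor products, so
$h_*(\C)=\pi^s_*(\C P^\infty_+)$ as rings. A family of rank-one
projections has as its class the line bundle it defines. So
$\kappa(\beta)$ is the reduced class of the Hopf bundle, which is a
Bott generator. This proves (1).

By \eqref{eq:snaith}, the induced map $h_*(F)[\beta^{-1}]\to K_*(F)$ is
bijective for $F=\C$. The algebra $D(U)$ is obtained from $0$ by
suspensions, stabilizations and cones of thin maps from the algebras
$S^k$. Localization is exact, so the five lemma shows that the map is
bijective for $F=D(U)$. Surjectivity gives (2). Injectivity gives (3),
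with $c$ a sufficiently suspended representative of a power of $\beta$.
\end{proof}

\begin{proposition}\label{prop:thin}
If $D$ and $D'$ are cellular, then every homogeneous class in
$E_*(\Omega;D,D')$ is represented by a thin equivariant homomorphism
$S^kD\to S^lD'\otimes\K$.
\end{proposition}

\begin{proof}
Call a class thin if it has such a representative. Tensoring with
$\id_{S^1}$ increases both $k$ and $l$ by one, and tensoring with a map
from Lemma~\ref{lem:snaith}(1) increases $l-k$ by two. So two thin
classes of the same degree have representatives with the same $k$ and
the same $l\ge1$. Concatenation and reflection in a coordinate of the
target now show that the thin classes of each degree form a subgroup.

We use induction on the construction of $D$. The operations $SD$ and
$D\otimes\K$ present no difficulty. So suppose that the result holds
for $D$, let $\alpha\colon S^k_U\to D$ be thin and equivariant, and let
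$\gamma\in E_*(\Omega;C_\alpha,D')$ be homogeneous. The restriction of
$\gamma$ to $SD$ is represented by the suspension of a thin equivariant
map $\psi\colon S^mD\to D''$, where $D''=S^lD'\otimes\K$. Replacing
$\alpha$ by $\id_{S^m}\otimes\alpha$ only suspends $C_\alpha$, so we
may assume that $m=0$.

The composite of $S\alpha$ with the inclusion $SD\to C_\alpha$ is
null-homotopic. Hence $\psi\alpha\colon S^k\to D''(U)$ has class zero,
by \eqref{eq:cell}. Take $c$ as in Lemma~\ref{lem:snaith}(3), and
replace $\alpha$ by $\id_{S^i}\otimes\alpha$ and $\psi$ by
$c\otimes\psi$. There is then a path of thin maps
$\phi_t\colon S^k\to D''(U)$, $-1\le t\le0$, with $\phi_{-1}=0$ and
$\phi_0=\psi\alpha$. Define $\chi\colon C_\alpha\to C_0((-1,1),D'')$ by
\[
\chi(a,f)(t)=\begin{cases}\phi_t(a)&\text{if }t\le0,\\
\psi(f(t))&\text{if }t\ge0.\end{cases}
\]
This map is thin and equivariant, and its restriction to $SD$ is
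homotopic to $S\psi$. By (E1), $\gamma-[\chi]$ factors through the
quotient map $C_\alpha\to S^k_U$. It is therefore thin, by
\eqref{eq:cell} and Lemma~\ref{lem:snaith}(2). So $\gamma$ is thin.
\end{proof}

\section{Continuous-trace models}\label{sec:CT}

Fix a separable $C^*$-algebra $A$ over $X$. We approximate $A$ by
cellular algebras, taking care that the limit is an algebra over $X$
and not merely over $\Omega$.

\begin{definition}
An \emph{$\cM$-pair} $(D,\xi)$ consists of an $\cM$-cellular algebra
$D$ and a class $\xi\in E_0(\Omega;D,A)$. A \emph{morphism}
$(D,\xi)\to(D',\xi')$ is a class $\gamma\in E_0(\Omega;D,D')$ with
$\xi'\circ\gamma=\xi$. A sequence of pairs and morphisms
\emph{converges at} $U$ if $\varinjlim K_*(D_k(U))\to K_*(A(U))$ is
bijective.
\end{definition}

\begin{lemma}\label{lem:attach}
Let $(D,\xi)$ be an $\cM$-pair, and let $U\in\cM$ and $i\in\{0,1\}$.
\begin{enumerate}
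\item If $\eta\in K_i(D(U))$ and $\xi_*\eta=0$, there is a morphism to
an $\cM$-pair that sends $\eta$ to zero.
\item If $\eta\in K_i(A(U))$, there is a morphism to an $\cM$-pair
$(D',\xi')$ with $\eta\in\xi'_*K_i(D'(U))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use Lemma~\ref{lem:snaith}(2) to represent $\eta$ by a thin
map $\alpha\colon S^k_U\to S^lD\otimes\K$ with $l$ odd. The inclusion
$S^{l+1}D\otimes\K\to C_\alpha$ kills $\eta$, and $\xi$ extends over it
because $\xi\circ[\alpha]=0$. For (2), the cone of the zero map
$S^i_U\to SD$ is $S^i_U\oplus S^2D$. Use $\eta$ on the first summand
and $\xi$ on the second.
\end{proof}

All the $K$-groups involved are countable. So by applying
Lemma~\ref{lem:attach} repeatedly, attending in turn to every element
at every stage, we obtain a sequence of $\cM$-pairs that converges at
each $U\in\cM$. This remains true if arbitrary morphisms of $\cM$-pairs
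are inserted between the steps.

\begin{lemma}\label{lem:split}
Put $\cM_n=\{O_n(x):x\in X\}$. Every $\cL_n$-pair $(D,\xi)$ has a
morphism to an $\cM_n$-pair.
\end{lemma}

\begin{proof}
Starting from $0$, choose a sequence of $\cM_n$-pairs $(D_k,\xi_k)$
that converges at each member of $\cM_n$. Let $U,V\in\cL_n$. A set
$O_n(x)$ is non-empty, and if it lies in $U\cup V$, then it lies in $U$
or in $V$. So $D_k(\emptyset)=0$ and $D_k(U\cup V)=D_k(U)+D_k(V)$. The
same holds for $A$. By the Mayer--Vietoris sequence of $[U]$ and $[V]$,
convergence at $U$, $V$ and $U\cap V$ implies convergence at $U\cup V$.
A non-empty member of $\cL_n\setminus\cM_n$ is the union of two smaller
members. So, by induction, the sequence converges at every
$U\in\cL_n$.

By \eqref{eq:cell} and the five lemma,
$\varinjlim E_*(\Omega;D,D_k)\to E_*(\Omega;D,A)$ is now bijective for
every $\cL_n$-cellular $D$. In particular $\xi$ factors through some
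$\xi_k$.
\end{proof}

We write $V\ll U$ if there is a compact set $F$ with
$V\subset F\subset U$.

\begin{lemma}\label{lem:shrink}
Every $\cL$-pair $(D,\xi)$ has a morphism to an $\cL$-pair $(D',\xi')$
such that $D'$ has the same underlying algebra as $D$, the morphism is
given by the identity map, and the new labels satisfy
$\ell'(\sigma)\ll\ell(\sigma)$ for all $\sigma$.
\end{lemma}

\begin{proof}
Choose $n$ such that $D$ is $\cL_n$-cellular. Write each $V\in\cL_n$ as
the union of an increasing sequence of sets $V^{(k)}\ll V$ in $\cL$.
For $U\in\cL_n$ put
\[
\theta_k(U)=\bigcup\{V^{(k)}:V\in\cL_n,\ V\subset U\}.
\]
Then $\theta_k(U)\ll U$, these sets increase to $U$, and $\theta_k$
preserves inclusions. So if we apply $\theta_k$ to all labels in the
construction of $D$, the attaching maps remain equivariant, and we get
a cellular algebra $D_k$. The identity maps $D\to D_{k+1}\to D_k$ are
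equivariant and induce
\[
\varinjlim E_*(\Omega;D_k,A)\longrightarrow E_*(\Omega;D,A).
\]
For a single cell this is the isomorphism
$\varinjlim K_*(A(\theta_k(U)))\to K_*(A(U))$. By the five lemma it is
an isomorphism for $D$. Take $D'=D_k$ with $k$ large.
\end{proof}

\begin{theorem}\label{thm:CT}
Let $A$ be a separable $C^*$-algebra over $X$. There are a separable
continuous-trace algebra $D$ over $X$ and a class $\xi\in E_0(X;D,A)$
that induces an isomorphism $K_*(D(U))\to K_*(A(U))$ for every open
$U\subset X$. If $A$ is nuclear and every $A(U)$ satisfies the UCT,
then $\xi$ is invertible.
\end{theorem}

\begin{proof}
Construct a sequence of $\cL$-pairs $(D_n,\xi_n)$, with morphisms
$\gamma_n$, that converges at every $U\in\cL$. Between consecutive
applications of Lemma~\ref{lem:attach}, insert one application of
Lemma~\ref{lem:shrink} and one of Lemma~\ref{lem:split}, the latter
with lattices $\cL_m$ for which $m\to\infty$.

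By Proposition~\ref{prop:thin}, $\gamma_n$ is represented by a thin
equivariant map $\phi_n\colon S^{k_n}D_n\to S^{l_n}D_{n+1}\otimes\K$
with $l_n-k_n$ even. For the steps from Lemma~\ref{lem:shrink} we use
the identity map. We turn these maps into an inductive sequence of
algebras $\widetilde D_n=S^{m_n}D_n\otimes\K$, with all $m_n$ even and
large enough for Lemma~\ref{lem:snaith}(1). Given $\widetilde D_n$,
apply the maps of that lemma in the first tensor factor until the
exponent exceeds $m_n+k_n$, and then apply
$\id\otimes\phi_n\otimes\id_\K$. After a reflection if necessary, this
is a thin equivariant map $\widetilde D_n\to\widetilde D_{n+1}$ that
represents $\gamma_n$.

The limit $D$ is an algebra over $\Omega$, and it has continuous trace
by Lemma~\ref{lem:CT}. As in the proof of that lemma, a point $\sigma$
of its spectrum determines a point $\sigma_n$ of the spectrum of
$\widetilde D_n$ for all large $n$. The labels $\ell(\sigma_n)$
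decrease. We have $\ell(\sigma_{n+1})\ll\ell(\sigma_n)$ for infinitely
many $n$, and $\ell(\sigma_n)\in\cM_m$ for pairs $(n,m)$ with both
entries arbitrarily large. So Lemma~\ref{lem:point} gives a point
$\rho(\sigma)\in X$. For $U\in\cL$ we have $\rho(\sigma)\in U$ if and
only if $\ell(\sigma_n)\subset U$ for some $n$, that is, if and only if
$\sigma$ is in the spectrum of $D(U)=\varinjlim\widetilde D_n(U)$. Thus
the structure map of $D$ takes values in $X$.

By (E1) there is $\xi\in E_0(\Omega;D,A)=E_0(X;D,A)$ that restricts to
every $\xi_n$. By continuity of $K$-theory it induces an isomorphism
for $U\in\cL$. Every open set is an increasing union of members of
$\cL$, so it does so for all open $U$. Under the last hypothesis, $D(U)$
and $A(U)$ are nuclear and satisfy the UCT. So $\xi$ is invertible over
each $U$, and (E2) applies.
\end{proof}

\section{Diagonals and the UCT}\label{sec:main}

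In this section we combine the two constructions. The first step moves
a continuous-trace algebra onto a presentation without changing its
$E$-theory.

\begin{proposition}\label{prop:spread}
Every separable continuous-trace algebra $D$ over $X$ is
$E(X)$-equivalent to a stable separable continuous-trace algebra $D_0$
whose spectrum, with its map to $X$, underlies a presentation of $X$.
If $D$ is commutative, the bundle of $D_0$ may be taken to be trivial.
\end{proposition}

\begin{proof}
Adding a copy of $C_0([0,1))$ over one point, we may assume that
$D\ne0$. Let $D_1=SD\otimes\K$, with spectrum $Q$ and structure map
$\rho\colon Q\to X$. Theorem~\ref{thm:pres} gives a presentation
$\pi'\colon P'\to X$, with maps $g_i$, and a map $\iota\colon Q\to P'$
such that $\pi'\circ\iota=\rho$. We may assume that $\id_{P'}$ is one of
the $g_i$. Regard
\[
D_2=C_0(P')\otimes D_1\otimes C_0([0,1))
\]
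as an algebra over $X$ through $\pi'$ on the first coordinate. It is
equivariantly contractible. The set $\{(\iota(q),q,0):q\in Q\}$ is
closed in its spectrum, and the corresponding quotient is $D_1$ as an
algebra over $X$. Let $P$ be the complement of this set and $D_0$ the
corresponding ideal. By (E1), $D_0$ is $E(X)$-equivalent to $SD_1$, and
hence to $D$. Its bundle is pulled back from that of $D_1$.

Choose a dense sequence $(y_k)$ in $Q\times(0,1)$, and equip $P$ with
the maps $(p,y)\mapsto(g_i(p),y_k)$. Let $W\subset P$ be open and
hereditary. If $(p,y)\in W$, then $(p,y_k)\in W$ for some $k$, so $W$
contains all points of $P$ over $p$. The projection $P\to P'$ is open
and surjective. It follows that the hereditary open subsets of $P$ are
exactly the preimages of those of $P'$. So $P$ is a presentation.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ be a stable, separable, nuclear $C^*$-algebra with
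$A\cong A\otimes\cO_\infty$. The following are equivalent:
\begin{enumerate}
\item[(i)] every ideal of $A$ satisfies the UCT;
\item[(ii)] $A$ has a $C^*$-diagonal;
\item[(iii)] $A$ has a Cartan subalgebra that separates ideals;
\item[(iv)] $A\cong C^*(\Gamma,\tau)$ for a twisted topological graph
such that all ideals of $C^*(\Gamma,\tau)$ are gauge-invariant.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $A\ne0$. Put $X=\Prim A$, and suppose that (i)
holds. By Theorem~\ref{thm:CT}, $A$ is $E(X)$-equivalent to a
continuous-trace algebra. By Propositions~\ref{prop:spread}
and~\ref{prop:B} it is then $E(X)$-equivalent to an algebra
$B=C^*(\Gamma,\tau)$ as in Section~\ref{sec:graph}. By (E3),
$A\cong B$. This gives (ii) and (iv).

The remaining implications follow from known results. Suppose that (ii)
holds, and write $A=C^*_r(G,\Sigma)$ with $G$ principal. As $A$ is
nuclear, $G$ is amenable \cite{Ta}. The ideals of the twisted algebra
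of an amenable principal groupoid correspond to the open invariant
subsets of its unit space \cite{Re1}. This gives (iii).

Under (iii), each ideal is generated by its intersection with the
Cartan subalgebra. So it is the twisted algebra of the restriction of
$G$ to an open invariant set. A nuclear reduced algebra of a twisted
second countable Hausdorff \'etale groupoid satisfies the UCT
\cite[Theorem~3.1]{BL}, so (i) holds.

Finally, suppose that (iv) holds. The quotient of a Cuntz--Pimsner
algebra by a gauge-invariant ideal is a Cuntz--Pimsner algebra over a
pullback of quotients of the coefficient algebra \cite{KatI}. Here that
pullback is separable and of type~I. So every quotient of $A$,
including $A$, satisfies the UCT \cite[Proposition~8.8]{KatC}. The
two-out-of-three property gives (i).
\end{proof}

\begin{corollary}\label{cor:uct}
Let $A$ be a separable nuclear $C^*$-algebra. All ideals of $A$ satisfy
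the UCT if and only if $A\otimes\cO_\infty\otimes\K$ has a
$C^*$-diagonal.
\end{corollary}

\begin{proof}
The ideals of the tensor product are the algebras
$J\otimes\cO_\infty\otimes\K$ for ideals $J$ of $A$, and each is
$KK$-equivalent to $J$.
\end{proof}

\begin{corollary}\label{cor:untwisted}
Let $A\ne0$ be as in Theorem~\ref{thm:main} and put $X=\Prim A$. If $A$
is $E(X)$-equivalent to a separable commutative algebra over $X$, then
$A$ has a $C^*$-diagonal and $A\cong C^*(\Gamma)\otimes\K$ for a
topological graph $\Gamma$. This applies to every stable, separable,
nuclear, $\cO_2$-stable $C^*$-algebra.
\end{corollary}

\begin{proof}
Propositions~\ref{prop:spread} and~\ref{prop:B} now produce the trivial
twist, and (E3) applies. If $A$ is $\cO_2$-stable, then its ideals are
$KK$-equivalent to $0$, so $A$ is $E(X)$-equivalent to $0$ by (E2).
\end{proof}

The last example uses the observation of Buss and Sims \cite{BS} that
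untwisted groupoid algebras are isomorphic to their opposites.

\begin{example}\label{ex:twist}
Let $X$ be the $3$-sphere, and let $D_k$ be the stable continuous-trace
algebra over $X$ with Dixmier--Douady class $k\in\Z$. Then
$K_0(D_0)=\Z$ and $K_0(D_k)=0$ for $k\ne0$ \cite{Ro}. The algebra
$A=D_1\otimes\cO_\infty$ satisfies the conditions of
Theorem~\ref{thm:main}.

It has no conjugate-linear automorphism that fixes every ideal. Indeed,
such a map would give a $C(X)$-linear isomorphism
$D_1\otimes\cO_\infty\cong D_{-1}\otimes\cO_\infty$, and tensoring over
$C(X)$ with $D_1$ would give $K_0(D_2)\cong K_0(D_0)$. Complex
conjugation of functions is such an automorphism for the algebras of
Section~\ref{sec:graph} when the twist is trivial, and for $C^*_r(G)$
when $C_0(G^{(0)})$ separates ideals. So no diagonal of $A$ has trivial
twist. By the proof of Corollary~\ref{cor:untwisted}, $A$ is also not
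$E(X)$-equivalent to a commutative algebra.
\end{example}

\begin{thebibliography}{99}

\bibitem{ABK} S. E. Arklint, R. Bentmann and T. Katsura, \emph{The
$K$-theoretical range of Cuntz--Krieger algebras}, J. Funct. Anal.
\textbf{266} (2014).

\bibitem{BL} S. Barlak and X. Li, \emph{Cartan subalgebras and the UCT
problem}, Adv. Math. \textbf{316} (2017).

\bibitem{BCSS} J. H. Brown, L. O. Clark, A. Sierakowski and A. Sims,
\emph{Purely infinite simple $C^*$-algebras that are principal groupoid
$C^*$-algebras}, J. Math. Anal. Appl. \textbf{439} (2016).

\bibitem{BS} A. Buss and A. Sims, \emph{Opposite algebras of groupoid
$C^*$-algebras}, Israel J. Math. \textbf{244} (2021).

\bibitem{DM} M. Dadarlat and R. Meyer, \emph{$E$-theory for
$C^*$-algebras over topological spaces}, J. Funct. Anal. \textbf{263}
(2012).

\bibitem{DPS} R. J. Deeley, I. F. Putnam and K. R. Strung,
\emph{Constructing minimal homeomorphisms on point-like spaces and a
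dynamical presentation of the Jiang--Su algebra}, J. Reine Angew. Math.
\textbf{742} (2018).

\bibitem{ES1} S. Evington and P. Sibbel, \emph{Principal groupoid
models for stable UCT Kirchberg algebras}, arXiv:2605.30147.

\bibitem{ES2} S. Evington and P. Sibbel, \emph{Every classifiable
simple $C^*$-algebra has a $C^*$-diagonal}, arXiv:2611.04648.

\bibitem{Ga1} J. Gabe, \emph{Lifting theorems for completely positive
maps}, J. Noncommut. Geom. \textbf{16} (2022).

\bibitem{Ga2} J. Gabe, \emph{Classification of $\cO_\infty$-stable
$C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{293} (2024).

\bibitem{HK} H. Harnisch and E. Kirchberg, \emph{The inverse problem
for primitive ideal spaces} (2005), arXiv:2401.05917.

\bibitem{Kat1} T. Katsura, \emph{A class of $C^*$-algebras generalizing
both graph algebras and homeomorphism $C^*$-algebras I, fundamental
results}, Trans. Amer. Math. Soc. \textbf{356} (2004).

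\bibitem{KatC} T. Katsura, \emph{On $C^*$-algebras associated with
$C^*$-correspondences}, J. Funct. Anal. \textbf{217} (2004).

\bibitem{KatI} T. Katsura, \emph{Ideal structure of $C^*$-algebras
associated with $C^*$-correspondences}, Pacific J. Math. \textbf{230}
(2007).

\bibitem{Kat4} T. Katsura, \emph{A class of $C^*$-algebras generalizing
both graph algebras and homeomorphism $C^*$-algebras IV, pure
infiniteness}, J. Funct. Anal. \textbf{254} (2008).

\bibitem{KMST} T. Katsura, P. S. Muhly, A. Sims and M. Tomforde,
\emph{Ultragraph $C^*$-algebras via topological quivers}, Studia Math.
\textbf{187} (2008).

\bibitem{Ki} E. Kirchberg, \emph{Das nicht-kommutative
Michael-Auswahlprinzip und die Klassifikation nicht-einfacher
Algebren}, in: $C^*$-algebras (M\"unster, 1999), Springer, 2000.

\bibitem{KR1} E. Kirchberg and M. R{\o}rdam, \emph{Infinite non-simple
$C^*$-algebras: absorbing the Cuntz algebra $\cO_\infty$}, Adv. Math.
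\textbf{167} (2002).

\bibitem{KR2} E. Kirchberg and M. R{\o}rdam, \emph{Purely infinite
$C^*$-algebras: ideal-preserving zero homotopies}, Geom. Funct. Anal.
\textbf{15} (2005).

\bibitem{Ku1} A. Kumjian, \emph{On $C^*$-diagonals}, Canad. J. Math.
\textbf{38} (1986).

\bibitem{Ku2} A. Kumjian, \emph{On certain Cuntz--Pimsner algebras},
Pacific J. Math. \textbf{217} (2004).

\bibitem{La} E. C. Lance, \emph{Hilbert $C^*$-modules}, Cambridge Univ.
Press, 1995.

\bibitem{HLi} H. Li, \emph{Twisted topological graph algebras}, Houston
J. Math. \textbf{43} (2017).

\bibitem{XLi} X. Li, \emph{Every classifiable simple $C^*$-algebra has
a Cartan subalgebra}, Invent. Math. \textbf{219} (2020).

\bibitem{MT} P. S. Muhly and M. Tomforde, \emph{Topological quivers},
Internat. J. Math. \textbf{16} (2005).

\bibitem{Pi} M. V. Pimsner, \emph{A class of $C^*$-algebras
generalizing both Cuntz--Krieger algebras and crossed products by
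$\Z$}, Fields Inst. Commun. \textbf{12} (1997).

\bibitem{PGM} \emph{A principal groupoid model for Kirchberg algebras},
preprint, arXiv:2612.15759.

\bibitem{RW} I. Raeburn and D. P. Williams, \emph{Morita equivalence
and continuous-trace $C^*$-algebras}, Amer. Math. Soc., 1998.

\bibitem{Re1} J. Renault, \emph{The ideal structure of groupoid crossed
product $C^*$-algebras}, J. Operator Theory \textbf{25} (1991).

\bibitem{Re2} J. Renault, \emph{Cartan subalgebras in $C^*$-algebras},
Irish Math. Soc. Bull. \textbf{61} (2008).

\bibitem{Ro} J. Rosenberg, \emph{Continuous-trace algebras from the
bundle theoretic point of view}, J. Austral. Math. Soc. Ser. A
\textbf{47} (1989).

\bibitem{RS} J. Rosenberg and C. Schochet, \emph{The K\"unneth theorem
and the universal coefficient theorem for Kasparov's generalized
$K$-functor}, Duke Math. J. \textbf{55} (1987).

\bibitem{Se} G. Segal, \emph{$K$-homology theory and algebraic
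$K$-theory}, in: Lecture Notes in Math. \textbf{575}, Springer, 1977.

\bibitem{Sn} V. Snaith, \emph{Localized stable homotopy of some
classifying spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{89}
(1981).

\bibitem{Sp} J. Spielberg, \emph{Graph-based models for Kirchberg
algebras}, J. Operator Theory \textbf{57} (2007).

\bibitem{Ta} T. Takeishi, \emph{On nuclearity of $C^*$-algebras of Fell
bundles over \'etale groupoids}, Publ. Res. Inst. Math. Sci.
\textbf{50} (2014).

\end{thebibliography}
\end{document}
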